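\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\ssm}{\smallsetminus}

\begin{document}
\title{Subsurface projections and the volume of a fibered 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the nonannular subsurface projections of a fibered hyperbolic
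3-manifold by its volume, with constants that are independent of the manifold,
the fibration and the genus. We also show that the volume is at least a
universal multiple of the absolute Euler characteristic of a fiber times the
translation length of its monodromy in the arc and curve graph. The proofs use
a bounded 3-cocycle built from the flat geometry of the fiber.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be an orientable hyperbolic 3-manifold of finite volume, and let $F$ be
a fiber of $M$ with monodromy $f$ and invariant foliations $\lambda^\pm$. For an
essential subsurface $W\subset F$, write $d_W=d_W(\lambda^-,\lambda^+)$ for the
distance between the projections of $\lambda^\pm$ to the arc and curve graph
$\A(W)$.

Minsky and Taylor found that these distances can be bounded independently of
the fiber. For a fully-punctured fibered face with veering triangulation $\tau$,
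they proved that
\[
3|\chi(W)|\,(d_W-8)<|\tau|
\]
whenever $W$ is a nonannular subsurface of a fiber in the face
\cite[Theorem 1.1]{MT17}. They later obtained a bound of the same form for every
face, with $\tau$ the veering triangulation of the complement of the singular
orbits \cite[Theorem 1.1]{MT22}. The number $|\tau|$ of tetrahedra depends on
the face, and it is not bounded in terms of $\vol(M)$.

Our main result replaces $|\tau|$ by the volume, and bounds all the subsurfaces
of a fiber at once. From now on \emph{subsurfaces} are connected, essential,
proper and nonannular, and $[W]$ runs over the $f$-orbits of their isotopy
classes. We write $x_+=\max(x,0)$.

\begin{theorem}[Volume bounds projections]\label{main}
There are universal constants $\beta,C$ such that, for every fiber $F$ of every
$M$ as above and every $k\ge1$,
\[
k\sum_{[W]\,:\,|\chi(W)|\ge k}(d_W-\beta)_+\ \le\ C\vol(M).
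\]
\end{theorem}

Taking $k=|\chi(W)|$ and $k=1$ gives the two cases of most interest.

\begin{corollary}\label{cor}
For every fiber $F$ of $M$ and every subsurface $W$ of $F$,
\[
|\chi(W)|\,(d_W-\beta)\le C\vol(M).
\]
Moreover $\sum_{[W]}(d_W-\beta)_+\le C\vol(M)$.
\end{corollary}

We have $\vol(M)\le v_3|\tau|$, where $v_3$ is the volume of the regular ideal
tetrahedron. So the first inequality contains the nonannular cases of both
theorems of Minsky and Taylor, apart from the values of the constants. Ours are
effective but much larger than theirs.

The same proof applies to the whole fiber. Let $\ell_\A(f)$ be the stable
translation length of $f$ on $\A(F)$.

\begin{theorem}[Volume bounds translation length]\label{whole}
There is a universal constant $C$ such that, for every fiber $F$ of every $M$ as
above,
\[
|\chi(F)|\cdot \ell_\A(f)\le C\vol(M).
\]
\end{theorem}

This is sharp in every genus $g\ge2$, up to the value of $C$. Indeed, a closed
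surface of genus $g$ has a filling pair of curves meeting at most $2g$ times
\cite{AH}. A product of large powers of the two Dehn twists has translation
length bounded below independently of $g$ \cite{AT}. Its mapping torus is a
Dehn filling of a link complement in $F\times S^1$ that can be triangulated with
$O(g)$ tetrahedra, so it has volume $O(g)$.

\subsection*{Limits of the results}
Annuli cannot be included. Composing a monodromy with powers of a Dehn twist
gives Dehn fillings of a single manifold, and these have bounded volume and
unbounded annular projections. We add nothing to the annular bounds or to the
subsurface dichotomy of \cite{MT17,MT22}.

By Corollary \ref{cor}, only subsurfaces with $|\chi(W)|\le C\vol(M)$ contribute
to the sums above (our $\beta$ is an integer). Dividing Theorem \ref{main} by
$k$ and summing over $k$ therefore gives
\[
\sum_{[W]}|\chi(W)|\,(d_W-\beta)_+\le C\vol(M)\bigl(1+(\log (C\vol(M)))_+\bigr).
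\]
We have not been able to decide whether the logarithm is necessary.

\subsection*{Related and motivating work}
Brock \cite{Brock} proved that $\vol(M)$ is comparable to the translation length
of $f$ on the pants graph, which is estimated by subsurface projections
\cite{MM2}. The constants in those results depend on $F$. For closed $M$, Viaggi
\cite{Viaggi} bounded $d_W$ by a universal multiple of
$|\chi(S)|^{346}/\mathrm{inj}(M)$, where $S$ is a fiber of least genus in the
same fibered cone. Combinatorial volume cocycles for pseudo-Anosov mapping tori
were constructed by Franceschini, Frigerio, Pozzetti and Sisto \cite{FFPS}, with
estimates that depend on the genus and on a coboundedness constant.

We use the flat convex hulls of \cite{MT17}, and we keep the word \emph{pocket}
for the region that a large projection occupies. Wide annuli were introduced by
Masur and Minsky \cite{MM1} and made quantitative by Bowditch \cite{Bow}. The
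observation that polynomial errors in $|\chi|$ cost only a bounded distance in
the curve graph is due to Aougab \cite{Aougab} and Bowditch \cite{Bow}. Our time
intervals follow Rafi \cite{Rafi}, and Lemma \ref{overlap} is a flat form of
Behrstock's inequality \cite{Beh}. The tangents in Section \ref{triangles} are
familiar from the theory of pseudo-triangulations \cite{PV}.

\subsection*{Summary of the paper}
The idea is to slice each pocket at about $d_W$ levels, and to measure each
slice with the bounded Euler class of $W$. This gives a 3-cocycle whose value on
$M$ is about $\sum|\chi(W)|\,d_W$. A universal bound on this cocycle bounds the
simplicial volume from below.

Section \ref{background} fixes notation. In Section \ref{pockets} we choose the
levels, and at each level a random pair of filling curves, called walls. In
Section \ref{crossing} we show that a side of a fat singularity-free triangle
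meets boundedly many walls on average. Section \ref{triangles} defines the
slices of a simplex. In Section \ref{cocycle} we show that the value of the
cocycle on a simplex is controlled by boundedly many such sides, and we deduce
the theorems.

\section{Background}\label{background}

\subsection{Arc and curve graphs}
As in \cite{MT17}, $d_W$ is the least distance between a vertex of
$\pi_W(\lambda^-)$ and a vertex of $\pi_W(\lambda^+)$. Pairs of pants have
bounded $\A(W)$ and will play no role.

Bowditch \cite{Bow} proved that two curves with
$2^m i(\alpha,\alpha')\le(|\chi(W)|-2)^{m+1}$ are at distance at most $2(m+1)$.
Combine this with the usual logarithmic bound when $|\chi(W)|$ is small, and
replace arcs by curves as in \cite[Section 2.1]{MT22}. One obtains the following.

\begin{lemma}\label{bowditch}
There is a universal integer $D\ge3$ such that two vertices of $\A(W)$ with
intersection number at most $(|\chi(W)|+1)^{40}$ are at distance at most $D$.
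\end{lemma}

Two curves at distance at least 3 \emph{fill} $W$. For any representatives, each
complementary region then carries a trivial or peripheral subgroup of $\pi_1W$,
and meets at most one component of $\partial W$.

\subsection{Flat geometry}
Give the interior of $F$ the flat structure $q$ whose vertical and horizontal
foliations are $\lambda^+$ and $\lambda^-$. The metric completion $\hat X$ of the
universal cover is CAT(0). Let $\V\subset\hat X$ be the set of
\emph{singularities}, namely the cone points and the completion points. Cone
angles are at least $3\pi$, and no saddle connection is horizontal or vertical.

Let $w(\gamma)$ and $v(\gamma)$ be the total horizontal and vertical lengths of
a path $\gamma$, and put
\[
|\gamma|_t=e^t w(\gamma)+e^{-t}v(\gamma).
\]
The flat structure $q_t$ \emph{at time $t$} is obtained by stretching
horizontally by $e^t$ and vertically by $e^{-t}$. The Euclidean length of
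$\gamma$ in $q_t$ lies between $|\gamma|_t/\sqrt2$ and $|\gamma|_t$. Areas and
geodesics do not depend on $t$.

Put $\Gamma=\pi_1M$ and $G=\pi_1F$. The group $\Gamma$ acts on $\hat X$ by
orientation-preserving affine maps. An element $g$ carries $q_t$ to
$q_{t+\varphi(g)}$, where $\varphi\colon\Gamma\to\mu\Z$ has kernel $G$ and
$e^\mu$ is the stretch factor of $f$.

We need the following facts from
\cite[Lemmas 2.5, 2.6, 5.1 and Proposition 5.2]{MT17}. They do not require $F$
to be fully-punctured.

\begin{proposition}[Hulls]\label{hull}
If $d_W>0$, there is a closed convex set $P\subset\hat X$, the \emph{hull} of
$W$, with these properties.
\begin{enumerate}
\item The interior of $P$ is connected and dense in $P$. Its frontier
$\partial P$ is a disjoint union of geodesic lines made of saddle connections.
\item The stabilizer of $P$ in $G$ is $\pi_1W$, and distinct $G$-translates of
$P$ have disjoint interiors.
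\item The quotient $W_q=P/\pi_1W$ is a copy of $W$ in which the
puncture-parallel boundary components are collapsed to points, called its
\emph{punctures}. No closed geodesic that meets its interior and misses its
punctures is peripheral.
\item Vertical and horizontal proper arcs of $W_q$ represent vertices of
$\pi_W(\lambda^+)$ and $\pi_W(\lambda^-)$, respectively.
\end{enumerate}
\end{proposition}

An \emph{essential path} is either a path in $P$ between two different boundary
lines or punctures, or a closed path in $W_q$ that misses the punctures and is
neither trivial nor peripheral. It need not be simple.

\begin{lemma}\label{cylinder}
Suppose that $P$ contains a singularity-free Euclidean disk of radius $R$ in
$q_t$, and that a concentric square of side $R/4$ does not embed in $W_q$. Then
$W_q$ contains an essential flat cylinder of height at least $R$.
\end{lemma}

\begin{proof}
Some nontrivial deck transformation takes one point of the square to another.
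Locally it is a translation or a half-turn, and a half-turn would fix a regular
point. So it is a translation by less than $R/2$. The closed geodesics in that
direction which pass within $R/2$ of the center sweep out the cylinder.
\end{proof}

\subsection{Simplicial volume}
In homological statements we replace $M$ and $F$ by their compact cores. By the
theorem of Gromov and Thurston \cite{Gromov,Thurston}, the infimum of the
$\ell^1$-norms of real singular cycles representing $[M,\partial M]$ is
$\vol(M)/v_3$.

\section{Walls and pockets}\label{pockets}

Put $\beta=102D$. Fix a finite set $\WW$ of subsurfaces with $d_W>\beta$, lying
in distinct $f$-orbits. A \emph{pocket} is a $\Gamma$-translate of the hull of a
member of $\WW$. Since $f$ has no periodic subsurface, the stabilizer of the
hull of $W$ in $\Gamma$ is still $\pi_1W$. We make each choice below for one
pocket in each orbit and transport it by $\Gamma$, shifting times by $\varphi$.

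For a pocket $P$, let $a$ be the area of $W_q$, let $\partial$ be the boundary
of $W_q$, and put
\[
n=|\chi(W)|+1,\qquad \Lambda=1000n^2,\qquad u=\sqrt a/\Lambda,\qquad
\delta_0=u/100.
\]
Note that $\Lambda\le n^{12}$. The data of a second pocket $P'$ will carry
primes.

\subsection{Wide annuli}

\begin{lemma}\label{wide}
If $|\partial|_t\le u$, then the interior of $W_q$ contains an annulus that
misses the punctures and is foliated by essential simple closed curves
$\alpha_t(r)$, $0\le r\le3u$. Along any path $\gamma$ in the annulus, $r$ varies
by at most $|\gamma|_t$.
\end{lemma}

\begin{proof}
Work in $q_t$ and put $R=\sqrt a/(4n)=250nu$. By Gauss--Bonnet, the angles at
interior singularities and punctures, together with the excesses over $\pi$ of
the boundary angles, sum to at most $6\pi|\chi(W)|$. So the $R$-neighborhood of
the singularities and the boundary has area at most
$3\pi|\chi(W)|R^2+Ru<a$. Hence $P$ contains a singularity-free disk of radius
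$R$. Let $Q$ be the concentric square of side $R/4$ with horizontal and vertical
sides. By Lemma \ref{cylinder} we may assume that $Q$ embeds in $W_q$.

Follow the vertical leaves outward from the top and bottom of $Q$. Almost every
one returns to $Q$ or reaches $\partial$, and those that reach $\partial$ have
measure at most $u$. The returning arcs are disjoint. They fall into at most
$3|\chi(W)|+7\le5n$ parallel classes, by the usual count of arcs in the
complement of $Q$, with the top and bottom regarded as two marked points. By
Gauss--Bonnet, each class fills a Euclidean rectangle, which we call a band.

The returning arcs cover length at least $R/5$ of the top of $Q$. So some band
of width at least $R/(50n)=5u$ has an end on the top. The same holds for the
bottom. If one of these bands joins the top to the bottom, close up a sub-band
of width $3u$ by a parallelogram in $Q$. Otherwise one band has both ends on the
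top and the other has both ends on the bottom. In that case take sub-bands of
width $3u$, and join their left ends and their right ends by two disjoint
parallelograms in $Q$.

Either way we get an annulus foliated by closed curves. The parallelograms have
slope at least 1 in absolute value, so the horizontal coordinate $r$ on the
bands extends with the required Lipschitz bound. The closed curves are
transverse to the horizontal foliation, so they minimize vertical length in
their homotopy class. That length is at least $R/4>|\partial|_t$, so they are
neither trivial nor peripheral.
\end{proof}

Write $\alpha_t$ for the isotopy class of these curves. For every path $\gamma$,
\begin{equation}\label{coarea}
\int_0^{3u}\#\bigl(\gamma\cap\alpha_t(r)\bigr)\,dr\le|\gamma|_t .
\end{equation}
By the coarea formula, some leaf has $|\alpha_t(r)|_t\le a/u=\Lambda^2u$.

Call a vertex of $\A(W)$ \emph{short at time $t$} if it has a representative
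with $|\gamma|_t\le\Lambda^3u$. By \eqref{coarea} and Lemma \ref{bowditch}, such
a vertex is within distance $D$ of $\alpha_t$. The curve $\alpha_t$ is short at
all times within $\log\Lambda$ of $t$.

\subsection{Wall times}
Define $t_\pm$ by $e^{t_+}w(\partial)=\delta_0=e^{-t_-}v(\partial)$. The vertical
proper arcs of $W_q$ have total transverse measure $w(\partial)/2$, and the
horizontal ones have total transverse measure $v(\partial)/2$. By averaging,
some vertical arc meets some horizontal arc at most
$4a/(w(\partial)v(\partial))$ times. If $t_+\le t_-$, this number is at most
$4a/\delta_0^2\le n^{40}$, which contradicts $d_W>D$. Hence $t_-<t_+$.

On $[t_-,t_+]$ we have $|\partial|_t\le2\delta_0$, so $\alpha_t$ is defined. At
time $t_+$ some vertical proper arc has length at most
$2a/\delta_0\le\Lambda^3u$, so it is short. Likewise some horizontal proper arc
is short at time $t_-$. Therefore $d(\alpha_{t_-},\alpha_{t_+})\ge d_W-2D$.

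Subdivide $[t_-,t_+]$ into steps of length at most $\log\Lambda$. In each step
$\alpha_t$ moves a distance at most $D$. Let $t_j$ be the first subdivision
point at which $d(\alpha_{t_-},\alpha_t)\ge4D(j-1)$, and write
$\alpha_j=\alpha_{t_j}$. This gives \emph{wall times} $t_1<\dots<t_N$ with
\begin{equation}\label{N}
N\ge \frac{d_W-2D}{4D},\qquad d(\alpha_j,\alpha_k)>3D\quad(j\ne k).
\end{equation}
The \emph{interval} of $P$ is $I=[t_2,t_{N-1}]$.

\begin{lemma}\label{times}
Let $\gamma$ be an essential path.
\begin{enumerate}
\item No vertex of $\A(W)$ is short at two wall times. In particular
$t_{j+1}-t_j>\log\Lambda$.
\item $|\gamma|_{t_j}\ge3u$ for all $j$ with at most one exception.
\item $|\gamma|_t>20|\partial|_t$ for all $t\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from \eqref{N}. If (2) failed, then by \eqref{coarea} the path
would miss some $\alpha_j(r)$ and some $\alpha_k(r')$ with $j\neq k$. These
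curves fill, so this is impossible.

Suppose that (3) fails at $t$. By symmetry assume
$e^tw(\partial)\ge|\partial|_t/2$. For $t'\in[t,t_+]$ we get
\[
|\gamma|_{t'}\le e^{t'-t}|\gamma|_t\le40e^{t'}w(\partial)\le40\delta_0<3u.
\]
Taking $t'=t_{N-1}$ and $t'=t_N$ contradicts (2).
\end{proof}

\subsection{Pockets that meet}
We say that two pockets \emph{meet} if their interiors intersect.

\begin{lemma}\label{overlap}
Let $P$ and $P'$ be distinct pockets that meet.
\begin{enumerate}
\item If $P\not\subset P'$, then $P$ has an essential path $\gamma$ with
$|\gamma|_t\le|\partial'|_t$ for all $t$.
\item If neither contains the other, then $I\cap I'=\emptyset$. If moreover $I$
precedes $I'$, then $w(\partial')\le w(\partial)$.
\item If $P'\subset P$, then $a'\le a$, and $I'$ contains at most one wall time
of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Some boundary line $l$ of $P'$ meets $\Int P$. Let $g\in G$ generate its
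stabilizer in $\pi_1W'$. Take a maximal open subinterval of $l$ that lies in
$\Int P$ and contains no puncture. If it is no longer than a period of $g$, its
closure is the required path. Otherwise $gP$ meets $P$, so $g\in\pi_1W$. Then
$l$ projects to a closed geodesic in $W_q$, which is essential by
Proposition \ref{hull}(3).

(2) By (1) and Lemma \ref{times}(3), the ratio $|\partial'|_t/|\partial|_t$ is
greater than 20 on $I$ and less than $1/20$ on $I'$. This ratio is monotone in
$t$, and it tends to $w(\partial')/w(\partial)$ as $t\to\infty$.

(3) Here $\pi_1W'\le\pi_1W$ and $a'\le a$. The line $l$ projects to a component
of $\partial W'$ that is an essential curve of $W$. For $t\in I'$ its length is
at most $2\delta_0'\le\sqrt a=\Lambda u$. So it is short in $W$ throughout $I'$,
and Lemma \ref{times}(1) applies.
\end{proof}

A \emph{wall} is a pair $(P,j)$ with $6\le j\le N-5$. It is \emph{blocked} by a
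pocket $P'\subsetneq P$ if $I'$ meets $[t_{j-3},t_{j+3}]$. A wall that is not
blocked is \emph{live}. A \emph{level} is a pair $\ell=(P,j)$ such that $(P,j)$
and $(P,j+1)$ are both live walls. Its \emph{span} is $[t_j,t_{j+1}]$, and its
\emph{window} is the subinterval $[t_j,t_j+1]$.

\begin{lemma}[Counting levels]\label{count}
The number of $\Gamma$-orbits of levels is at least
$\frac1{4D}\sum_{W\in\WW}(d_W-\beta)$.
\end{lemma}

\begin{proof}
Charge each blocked wall, equivariantly, to a pocket that is maximal under
inclusion among those that block it. If $P'$ blocks $(P,j)$, then
Lemma \ref{overlap}(3) gives $I'\subset(t_{j-4},t_{j+4})\subset I$. The same
lemma shows that $P'$ blocks at most 7 walls of $P$.

Suppose that $P'$ is charged by walls of two pockets $P_1$ and $P_2$. These
pockets meet and their intervals both contain $I'$. By Lemma \ref{overlap}(2)
they are nested, say $P_1\subsetneq P_2$. But then $P_1$ blocks every wall of
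$P_2$ that $P'$ blocks, contradicting maximality.

So there are at most $7|\WW|$ orbits of blocked walls. Each pocket has $N-11$
pairs of consecutive walls, and a blocked wall spoils at most two. There are
thus at least $\sum_W(N-25)$ orbits of levels. Now apply \eqref{N}.
\end{proof}

The vertical and horizontal \emph{scales} at the time $t_j$ are
\[
\vv_j=ue^{t_j},\qquad \ww_j=ue^{-t_j}.
\]
By Lemma \ref{times}(1), $\vv_{j+1}\ge2\vv_j$ and $\ww_{j+1}\le\ww_j/2$. This
growth persists when we pass from one pocket to another.

\begin{lemma}[Ordering the scales]\label{order}
Let $(P,j)$ and $(P',k)$ be distinct live walls with $t_j\le t'_k$, and suppose
that $P$ and $P'$ meet. Then
\[
t_{j+1}\le t'_k,\qquad \vv_{j+1}\le\vv'_k,\qquad \ww'_{k-1}\le\ww_j .
\]
In particular, distinct levels whose pockets meet have spans with disjoint
interiors.
\end{lemma}

\begin{proof}
We prove the first two inequalities. The third follows by reversing time and
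exchanging the two foliations. The case $P=P'$ is clear.

If $P\subsetneq P'$, then $I$ precedes $t'_{k-3}$ because $(P',k)$ is live. So
$t_{j+1}\le t'_{k-1}$, and
$\vv_{j+1}\le\sqrt{a'}\,e^{t'_{k-1}}=\Lambda'u'e^{t'_{k-1}}\le\vv'_k$.

Now suppose $P\not\subset P'$. By Lemmas \ref{overlap}(1) and \ref{times}(2),
$|\partial'|_{t_m}\ge3u$ for some $m\in\{j+1,j+2\}$. We claim that $t_m<t_k'$
and $e^{t_m}w(\partial')\le u$. If the pockets are not nested, then $I$ precedes
$I'$ and $e^{t_m}w(\partial')\le e^{t_m}w(\partial)\le\delta_0$. If
$P'\subsetneq P$, then $I'$ comes after $t_{j+3}$, so
$e^{t_m}w(\partial')\le e^{t_m-t'_k}\delta_0'\le\sqrt a/\Lambda=u$. This proves
the claim. Hence $e^{-t_m}v(\partial')\ge2u$, and
\[
\vv_{j+1}\le v(\partial')=\delta_0'e^{t'_-}\le\vv'_k .\qedhere
\]
\end{proof}

\section{Segments that cross walls}\label{crossing}

For each orbit of live walls, choose $r$ uniformly at random in $[u,2u]$.
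\emph{Realize} the wall $(P,j)$ as the preimage of $\alpha_j(r)$ in $P$. By
\eqref{coarea}, the probability that a segment $J$ meets this wall is at most
\begin{equation}\label{prob}
\frac{|J|_{t_j}}u=\frac{v(J)}{\vv_j}+\frac{w(J)}{\ww_j}.
\end{equation}

Call a straight segment $J\subset\hat X$ \emph{free at time $t$} if it is a side
of a Euclidean triangle with singularity-free interior whose angles at the two
ends of $J$ are at least $\pi/6$ in $q_t$.

\begin{proposition}[Few crossings]\label{few}
Suppose that $J$ is free at all times in a compact interval $E$. Among the
levels whose windows meet $E$, the expected number that have a wall meeting $J$
is at most $3000$.
\end{proposition}

\begin{proof}
For $t\in E$, let $\Delta_t$ be a singularity-free triangle with base $J$ and
base angles exactly $\pi/6$ in $q_t$. For any pocket $P$, the set $\partial P$
meets the interior of $\Delta_t$ in straight chords. Each chord lies in one
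saddle connection, so it has Euclidean length at most $b=|\partial|_t$.

\emph{Step 1: the pockets form three classes.} Suppose that $J$ meets $\Int P$
and that $t\in E\cap I$. Let $y$ be an endpoint of the segment $J\cap P$ that is
interior to $J$. A chord runs from $y$ to another side of $\Delta_t$, so $y$ is
within Euclidean distance $2b$ of an endpoint of $J$.

If $J\cap P$ contained neither endpoint of $J$ and lay in one half of $J$, it
would therefore be an essential path with $|J\cap P|_t\le3b$. This contradicts
Lemma \ref{times}(3). So $J\cap P$ contains the first endpoint of $J$, or
contains the last endpoint, or has the midpoint in its interior.

This sorts the relevant levels into three classes. Two pockets from one class
share a subsegment of $J$. By convexity they share an open subset of
$\Delta_t$, so they meet. Fix a class. By Lemma \ref{order}, all but at most two
of its levels have span contained in $E$. Consider the walls of these remaining
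levels that meet $J$ with positive probability.

\emph{Step 2: each such wall $(P,j)$ satisfies}
\begin{equation}\label{size}
v(J)\le120\,\vv_{j+1},\qquad w(J)\le120\,\ww_{j-1}.
\end{equation}
Work at time $t=t_j\in E$, and let $L$ be the Euclidean length of $J$. Some
point $z\in J$ lies on a lift of $\alpha_j(r)$ with $u\le r\le2u$. The Euclidean
distance from $z$ to $\partial P$ is at least $u/\sqrt2$, while $b\le u/50$.

If $L<u/\sqrt2$, then $\Delta_t\subset P$. Otherwise $L\ge35b$. Then every chord
cuts off a corner of $\Delta_t$ of diameter at most $2b$, and $z$ lies in none
of these corners. So $P$ contains the rest of $\Delta_t$. In both cases $P$
contains the disk of radius $R=L/20\ge|J|_t/30$ about the incenter of
$\Delta_t$.

Let $s$ be either $t_{j+1}-t_j$ or $t_j-t_{j-1}$, so that $e^s>\Lambda$. We claim
that $R\le4ue^s$. This is clear if $R\le4\sqrt a=4\Lambda u$. If $R>4\sqrt a$,
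then Lemma \ref{cylinder} gives a cylinder whose core $\gamma$ has
$|\gamma|_t\le2a/R$. This curve is short at $t_j$, so it is not short at
$t_{j\pm1}$. Thus $2ae^s/R>\Lambda^3u$, which again gives the claim. Hence
$|J|_{t_j}\le120ue^s$ for both choices of $s$, and \eqref{size} follows.

\emph{Step 3: summation.} List these walls in order of time. The list is finite
because their times lie in $E$, and there are only finitely many possible such
times. Let $\vv^{(m)},\ww^{(m)}$ be their scales, for $1\le m\le m_*$. Apply
\eqref{size} to the first and last walls. Lemma \ref{order} then gives, for
$1<m<m_*$,
\[
\frac{v(J)}{\vv^{(m)}}\le120\cdot2^{2-m},\qquad
\frac{w(J)}{\ww^{(m)}}\le120\cdot2^{m+1-m_*}.
\]
By \eqref{prob}, the expected number of these walls that meet $J$ is at most
$2+240+240$. Each wall belongs to at most two levels, so the total over the
three classes is at most $3(2+2\cdot482)\le3000$.
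\end{proof}

\section{Flat triangles and their tangents}\label{triangles}

We use alternating real chains on the set $\hat X$. Thus a $k$-simplex is a
$(k+1)$-tuple of points, and every cycle of positive degree is a boundary. An
oriented saddle connection is identified with its pair of endpoints.

A direction $\theta\in\R P^1$ is \emph{generic} if no saddle connection has that
direction. The horizontal direction $0$ and the vertical direction $\infty$ are
generic. By the \emph{$\theta$-leaf} through a singularity we mean the union of
all its prongs in direction $\theta$. For generic $\theta$, each leaf is convex
and contains at most one point of $\V$. The space of leaves is an $\R$-tree, and
geodesics of $\hat X$ project to its segments.

\subsection{Tangents}
Let $T\in\V^3$, and consider the geodesic triangle with these vertices. If its
three sides have a common point, call $T$ \emph{degenerate}. In that case put
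$\epsilon(T)=0$, and let $s_\theta(T)$ and $\xi_T(\theta,\theta')$ be the common
point, which lies in $\V$.

Otherwise, delete the segments shared by two sides. What remains bounds a disk
$\Pi$ with three corners. Put $\epsilon(T)=1$ if the vertices occur in
counterclockwise order, and $\epsilon(T)=-1$ if not. Away from the corners, the
inner angles of $\Pi$ are at least $\pi$. By Gauss--Bonnet, the three corner
angles, the excesses over $\pi$ of the other inner angles, and the excesses over
$2\pi$ of the interior cone angles add up to $\pi$.

It follows that $\Pi$ has no interior singularity. It also follows that, as we
travel counterclockwise around $\partial\Pi$, the unoriented direction of the
boundary rotates clockwise exactly once around $\R P^1$. Here the direction
turns through the inner angle at a corner, and through the excess at any other
vertex. So a generic direction $\theta$ is passed at exactly one vertex, which
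we call $s_\theta(T)$.

If $s_\theta(T)$ is a corner, one prong of its $\theta$-leaf enters $\Pi$ there.
Otherwise two opposite prongs do. Extend them until they hit $\partial\Pi$. The
resulting segment is the \emph{$\theta$-tangent} of $T$. A generic leaf meets
each side at most once, so the tangent meets all three sides of $\Pi$.

Two disjoint compact connected subsets of a disk cannot both meet all three
sides, since $K_{3,3}$ is not planar. So the tangents in distinct directions
$\theta,\theta'$ intersect, in a point that we call $\xi_T(\theta,\theta')$.
Three tangents that are not concurrent bound a Euclidean triangle in $\Pi$. For
every $T$ we put
\[
o(T)=\xi_T(0,\infty).
\]

Given $x_0,\dots,x_3\in\V$, let $T_i$ be the triple that omits $x_i$, and put
$\eta_i=(-1)^i\epsilon(T_i)$.

\begin{lemma}\label{tangent}
Let $\theta\ne\theta'$ be generic.
\begin{enumerate}
\item The four points $s_\theta(T_i)$ coincide in pairs.
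\item If $T_i$ and $T_j$ have the same $s_\theta$ and the same $s_{\theta'}$,
then $\xi_{T_i}(\theta,\theta')=\xi_{T_j}(\theta,\theta')$.
\item For $x,y\in\V$, let $U(x,y)$ be the sum of those saddle connections in the
geodesic from $x$ to $y$ whose directions lie in the clockwise arc from $\theta$
to $\theta'$. Then
$\partial(\delta U(T))=\epsilon(T)\bigl(s_{\theta'}(T)-s_\theta(T)\bigr)$.
\item The $0$-chain $\sum_i\eta_is_\theta(T_i)$ does not depend on $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leaf through $s_\theta(T)$ meets all three sides, so it is the median of $T$
in the tree of leaves. The four medians of four points in a tree coincide in
pairs, which gives (1). Two leaves in different directions meet in at most one
point, which gives (2). In $\delta U(T)$ the shared segments cancel, leaving the
part of $\partial\Pi$ that runs from $s_\theta(T)$ to $s_{\theta'}(T)$, with
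sign $\epsilon(T)$. This gives (3), and (4) follows from $\delta\delta U=0$.
\end{proof}

\subsection{Slices}
Let $\theta^\pm(t)$ be the directions of slope $\pm e^{2t}$ in $q$. These are
the diagonals of $q_t$. Call $t$ \emph{generic} if both are generic, which
excludes only countably many $t$. For generic $t$, write
$s_\pm(T)=s_{\theta^\pm(t)}(T)$. Let $U_t$ be the cochain of
Lemma \ref{tangent}(3) for the arc from $\theta^-(t)$ to $\theta^+(t)$. It
records the saddle connections that are steeper than the diagonals. Define the
\emph{slices} of a triple and of a quadruple at time $t$ by
\[
S_t(T)=\epsilon(T)\Bigl(\bigl(s_-(T),o(T)\bigr)+\bigl(o(T),s_+(T)\bigr)\Bigr),
\qquad Z_t=\sum_i(-1)^iS_t(T_i).
\]
By Lemma \ref{tangent}(3), both $\delta U_t(T)-S_t(T)$ and $Z_t$ are 1-cycles.
When $|t|$ is large, $s_+(T)=s_-(T)$, and so $S_t(T)=0$.

\begin{lemma}[Vanishing]\label{vanish}
Let $p$ be a map from $\hat X$ to any set. Suppose that $p(o(T_i))=p(o(T_j))$
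whenever $s_+(T_i)=s_+(T_j)$ or $s_-(T_i)=s_-(T_j)$. Then $p_*Z_t=0$.
\end{lemma}

\begin{proof}
If all the $p(o(T_i))$ are equal, then $p_*Z_t$ is the cone from that point over
the image of $\sum\eta_i(s_+(T_i)-s_-(T_i))$, which is zero.

Otherwise the two pairings given by Lemma \ref{tangent}(1) must agree. Call the
two pairs unprimed and primed. Their common points are $s_\pm$ and $s'_\pm$,
with $s_+\ne s'_+$ and $s_-\neq s_-'$. Let $m$ and $m'$ be the sums of the
$\eta_i$ over the two pairs. By Lemma \ref{tangent}(4),
\[
m(s_+-s_-)+m'(s'_+-s'_-)=0.
\]
If both terms vanish, then each pair contributes zero to $p_*Z_t$.

If not, then $s_+=s'_-$, $s_-=s'_+$ and $m=m'\neq0$. All four triples are then
nondegenerate, so $m=m'=\pm2$ and all the $\eta_i$ are equal. By
Lemma \ref{tangent}(4), $\sum_is_\theta(T_i)=2s_++2s'_+$ for every generic
$\theta$. This is impossible, because each of the three corners of $T_0$ occurs
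as $s_\theta(T_0)$ for some generic $\theta$.
\end{proof}

\section{The cocycle and bounded projections}\label{cocycle}

\subsection{Euler cocycles of levels}
Let $\ell=(P,j)$ be a level, with its two walls realized as in
Section \ref{crossing}. A complete hyperbolic metric of finite area on $\Int W$
gives an action of $\pi_1W$ on $\partial\HH^2$. The two walls fill $W$, so each
component of their complement in $\hat X$ has trivial or peripheral stabilizer
in $\pi_1W$. We can therefore choose a $\pi_1W$-equivariant \emph{labeling}
\[
p_\ell\colon\hat X\to\partial\HH^2
\]
that is constant on each such component. We make these choices
$\Gamma$-equivariantly in $\ell$. A component containing a boundary line or a
puncture is necessarily labeled by the corresponding parabolic point.

Let $A_\ell(x,y,z)\in\{0,\pm1\}$ be the cyclic orientation of the three labels.
This is an alternating 2-cocycle, equal to $1/\pi$ times the signed area of the
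ideal triangle that the labels span. For a 1-cycle $Z$, write $A_\ell[Z]$ for its
value on any 2-chain with boundary $Z$. This number is zero if
$(p_\ell)_*Z=0$.

\begin{lemma}\label{one}
If the pockets of $\ell$ and $\ell'$ do not meet, then $A_\ell$ and $A_{\ell'}$
are never both nonzero on the same triple.
\end{lemma}

\begin{proof}
Let $Y$ be the component of $\hat X\ssm\Int P$ that contains $P'$. It misses the
walls of $\ell$, so $p_\ell$ is constant on it. Its complement is connected and
misses $P'$, so $p_{\ell'}$ is constant there. Of any three points, two lie in
$Y$ or two lie in its complement.
\end{proof}

In particular the sum $\bar A_\ell$ of the cocycles $A_{g\ell}$, over the
$G$-orbit of $\ell$, is well defined and $G$-invariant. Pull it back by an
equivariant map $\widetilde F\to\hat X$ that sends boundary components to their
completion points. The resulting class in $H^2(F,\partial F)$ does not depend on
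the map, and
\begin{equation}\label{euler}
\langle\bar A_\ell,[F,\partial F]\rangle=2|\chi(W)|.
\end{equation}
To see this, realize $W$ as a compact subsurface of the interior of $W_q$ that
contains the walls in its interior. Triangulate $F$ with $W$ as a subcomplex.
Triangles outside $W$ have constant labels and contribute nothing. The labels
send $\partial W$ to the cusps, so the triangles of $W$ contribute $1/\pi$ times
the hyperbolic area of $\Int W$.

\subsection{The cocycle}
Write $\widetilde M=\widetilde F\times\R$, where $g\in\Gamma$ shifts the height
by $\varphi(g)$. Fix a $\Gamma$-equivariant map $\widetilde M\to\V$, not
necessarily continuous, that sends each boundary component to its completion
point. A singular simplex in $\widetilde M$ then determines a tuple in $\V$,
by way of its vertices. For a singular 3-simplex $\sigma$, put
\[
c(\sigma)=\sum_\ell\int_{\text{window of }\ell}A_\ell[Z_t(\sigma)]\,dt .
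\]
Only finitely many terms are nonzero. Indeed, $Z_t(\sigma)$ takes finitely many
values and vanishes for large $|t|$, and Lemma \ref{one} applies within each
$G$-orbit. The cochain $c$ is $\Gamma$-invariant and vanishes on simplices in
$\partial\widetilde M$.

\begin{proposition}[Value]\label{value}
For every realization of the walls, $c$ is a relative cocycle on $M$, and
\[
|\langle c,[M,\partial M]\rangle|=2\sum_{[\ell]}|\chi(W_\ell)|,
\]
where the sum is over the $\Gamma$-orbits of levels and $W_\ell$ is the
subsurface of $\ell$.
\end{proposition}

\begin{proof}
Fix a level $\ell$ and a generic time $t$ in its window. For $m\in\Z$, let
$\bar A_m=\bar A_{g\ell}$, where $\varphi(g)=m\mu$. The contribution of the orbit
of $\ell$ to $c$ is the average over $t$ of the cochain
$c_t=\sum_m\bar A_m[Z_{t+m\mu}]$. Define
\[
B_m(T)=\bar A_m\bigl[\delta U_{t+m\mu}(T)-S_{t+m\mu}(T)\bigr],
\qquad\text{so that}\qquad \delta B_m=-\bar A_m[Z_{t+m\mu}].
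\]
For $x,y\in\V$, let $\gamma(x,y)$ be the sum of all the saddle connections in the
geodesic from $x$ to $y$. Put $A'_m(T)=\bar A_m[\delta\gamma(T)]$. This differs
from $\bar A_m$ by the coboundary of the $G$-invariant cochain
$\bar A_m[\gamma(x,y)-(x,y)]$, so it also satisfies \eqref{euler}.

For fixed $T$ we have $B_m(T)=0$ when $m\gg0$, and $B_m(T)=A'_m(T)$ when
$m\ll0$. Let $h_m$ be the 0-cochain on $\widetilde M$ that equals 1 above height
$t+m\mu$ and 0 elsewhere. Then
\[
B=\sum_m\bigl(B_m-h_m\smile A'_m\bigr)
\]
is a finite sum on each simplex. It is $\Gamma$-invariant and vanishes on the
boundary, and
\[
-c_t=\delta B+\sum_m\delta h_m\smile A'_m .
\]
The last sum is the transfer to $M$ of the cocycle $\delta h_0\smile A'_0$ on
$F\times\R$. Since $\delta h_0$ is Poincar\'e dual to the fiber, its value on
$[M,\partial M]$ is $\pm\langle A'_0,[F,\partial F]\rangle=\pm2|\chi(W_\ell)|$.
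The sign depends only on the orientation conventions. Now average over $t$ and
sum over the orbits.
\end{proof}

\begin{proposition}[Bound]\label{bound}
There is a universal constant $C_0$ such that, for every $\sigma$, the number
$|c(\sigma)|$ is bounded by a function of the random walls whose expectation is
at most $C_0$.
\end{proposition}

\begin{proof}
The cycle $Z_t=Z_t(\sigma)$ has at most eight edges, so coning it to a point
gives $|A_\ell[Z_t]|\le8$. By Lemma \ref{order}, the levels whose windows contain
a given $t$ have pockets that do not meet. Lemma \ref{one} therefore gives the
stronger estimate
\begin{equation}\label{eight}
\sum_{\ell\,:\,t\,\in\,\text{window of }\ell}|A_\ell[Z_t]|\le8 .
\end{equation}

Fix a bounded interval outside which $Z_t=0$. There are twelve ways to choose a
pair $\{i,j\}\subset\{0,1,2,3\}$ and a sign $\pm$. For each choice, let $\Theta$
be the set of generic $t$ in this interval with $s_\pm(T_i)=s_\pm(T_j)$. If
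$\Theta$ is nonempty, choose $\tau_1\le\tau_2$ in $\Theta$ within distance 1 of
its infimum and its supremum, respectively. Call a time \emph{exceptional} if it
is within 1 of some such $\tau_1$ or $\tau_2$. The exceptional times have measure
at most 48. By \eqref{eight}, they contribute at most $8\cdot48$ to
$|c(\sigma)|$.

The other times in $\Theta$ lie in $E=[\tau_1+1,\tau_2-1]$. Suppose that $E$ is
nonempty, and put $\theta_1=\theta^\pm(\tau_1)$ and
$\theta_2=\theta^\pm(\tau_2)$. For $T=T_i$ and for $T=T_j$, consider the path
\[
o(T)=\xi_T(0,\infty)\ \longrightarrow\ \xi_T(\theta_1,\infty)\ \longrightarrow\
\xi_T(\theta_1,\theta_2),
\]
which follows first the vertical tangent and then the $\theta_1$-tangent. By
Lemma \ref{tangent}(2) the two paths end at the same point. So $o(T_i)$ is
joined to $o(T_j)$ by at most four segments, where we discard any that are
points. These segments do not depend on the level or on the walls.

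We claim that each of them is free at every $t\in E$. In $q_t$, the slope of
$\theta_1$ has absolute value at most $e^{-2}$. The slope of $\theta_2$ has the
same sign and absolute value at least $e^2$. The first segment of each path is
the vertical side of the right triangle bounded by the tangents in directions
$0,\theta_1,\infty$. Both adjacent angles exceed $\pi/4$. The second segment is
the $\theta_1$-side of the triangle bounded by the tangents in directions
$\theta_1,\theta_2,\infty$. One adjacent angle is obtuse, and the other is at
least $\arctan e^2-\arctan e^{-2}>\pi/4$. This proves the claim.

Now suppose that $A_\ell[Z_t]\ne0$ for a generic, nonexceptional $t$ in the
window of $\ell$. By Lemma \ref{vanish}, for one of the twelve choices we have
$t\in\Theta$ and $p_\ell(o(T_i))\ne p_\ell(o(T_j))$. Then the window of $\ell$
meets $E$, and one of the four segments meets a wall of $\ell$. There are at
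most 48 segments in all. By Proposition \ref{few}, the expected number of levels
that arise in this way is at most $48\cdot3000$. Each contributes at most 8, so
we may take $C_0=8\cdot48\cdot3001$.
\end{proof}

\subsection{Proofs of the main theorems}
Let $z=\sum z_\sigma\sigma$ be a real cycle representing $[M,\partial M]$. By
Proposition \ref{value}, for every realization of the walls we have
$2\sum_{[\ell]}|\chi(W_\ell)|\le\sum|z_\sigma|\,|c(\sigma)|$. Take expectations
using Proposition \ref{bound}, and then take the infimum over $z$. This gives
\begin{equation}\label{key}
2\sum_{[\ell]}|\chi(W_\ell)|\le C_0\vol(M)/v_3 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\WW$ be any finite set of subsurfaces in distinct $f$-orbits with
$|\chi(W)|\ge k$ and $d_W>\beta$. Lemma \ref{count} and \eqref{key} give
\[
k\sum_{W\in\WW}(d_W-\beta)\le\frac{2DC_0}{v_3}\vol(M).
\]
As $\WW$ is arbitrary, the theorem holds with $C=2DC_0/v_3$.
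\end{proof}

\begin{proof}[Proof of Theorem \ref{whole}]
Let $m$ be large. We run the same argument in the mapping torus $M_m$ of $f^m$,
so that $\Gamma$ is replaced by $\varphi^{-1}(m\mu\Z)$ and $\mu$ by $m\mu$. Take
$W=F$, $P=\hat X$ and $\partial=\emptyset$, and put $[t_-,t_+]=[0,m\mu]$. The
pockets are the copies of $\hat X$ equipped with the translates of this time
interval.

Lemma \ref{wide} applies at all times. One of the curves $f^{\pm m}(\alpha_{t_-})$
is short at time $t_+$, so
$d(\alpha_{t_-},\alpha_{t_+})\ge m\,\ell_\A(f)-D$. The construction of wall times
therefore gives $N\ge(m\,\ell_\A(f)-D)/(4D)$, and Lemma \ref{times}(1) holds as
before. Declare every wall live, so that there are at least $N-11$ orbits of
levels.

Lemma \ref{order} is immediate, because $u$ is the same for all pockets and their
intervals are disjoint. In the proof of Proposition \ref{few} there are no
chords, so there is a single class and $\Delta_t\subset P$. The rest of the
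argument is unchanged, and \eqref{key} becomes
\[
2|\chi(F)|\left(\frac{m\,\ell_\A(f)-D}{4D}-11\right)
\le\frac{C_0}{v_3}\vol(M_m)=\frac{C_0\,m}{v_3}\vol(M).
\]
Divide by $m$ and let $m\to\infty$.
\end{proof}

\end{document}
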